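\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Isom}{Isom}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\begin{document}

\title{Hyperbolic orbifolds and smooth five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed smooth 5-manifold, orientable or not, is PL homeomorphic to the quotient of $H^5$ by a cocompact lattice. This answers a question of Gromov in dimension five. All the lattices have finite index in one Coxeter group, generated by the reflections in the faces of a prism. There are no compact right-angled polytopes in $H^5$; in their place we build Coxeter polytopes with angles $\pi/2$ and $\pi/4$ whose boundaries are as finely divided as we please. The other ingredient is an $h$-principle for branched covers whose branch loci lie in coordinate hyperplanes.
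\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article is about the quotients of hyperbolic space by cocompact discrete groups which are allowed to have torsion. Gromov asked whether every closed smooth $n$-manifold is PL homeomorphic to such a quotient \cite{gromov}. The question was recorded by Fine and Panov \cite[\S6.2]{FP}, who use hyperbolic orbifolds to construct non-K\"ahler manifolds. Panov and Petrunin asked in addition whether the finite-index subgroups of a single lattice might suffice \cite[Question 2.2]{PP}. We show that both questions have a positive answer when $n=5$.

\begin{theorem}\label{main}
Let $W\subset\Isom(H^5)$ be the cocompact Coxeter group with diagram
\[
\bullet\overset{5}{\text{------}}\bullet\text{------}\bullet\text{------}\bullet\text{------}\bullet\overset{4}{\text{------}}\bullet\cdots\cdots\bullet
\]
For every closed connected smooth 5-manifold $M$ there is a subgroup $\Gamma\subset W$ of finite index such that $H^5/\Gamma$ is PL homeomorphic to $M$.
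\end{theorem}

By Selberg's lemma, it follows that every closed smooth 5-manifold is the quotient of a closed hyperbolic 5-manifold by a finite group of isometries. It also follows that the action of $W$ on $H^5$ is telescopic in the sense of \cite{PP}: every finitely presented group is the fundamental group of one of the spaces $H^5/\Gamma$.

We first review earlier work and then describe the proof.

\subsection{Lower dimensions}

The case of surfaces is elementary. Hilden, Lozano, Montesinos and Whitten \cite{HLMW} proved that every closed oriented 3-manifold underlies a finite cover of one hyperbolic orbifold, which is assembled from a right-angled dodecahedron. In dimension four, Panov and Petrunin \cite{PP} used the right-angled 120-cell to realise every finitely presented group as the fundamental group of a quotient; this was applied to symplectic 6-manifolds in \cite{FP2}. More recently Stover \cite{stover} realised $\mathbb{CP}^2$, and Lin and Martelli \cite{LM} realised infinitely many symplectic 4-manifolds. We will not need any result on the realisation of 3- or 4-manifolds.

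\subsection{Dimension five}

Compact right-angled polytopes do not exist in $H^n$ for $n\geq5$ \cite{PV}. There are compact Coxeter polytopes in $H^5$, beginning with the prisms of Makarov \cite{makarov}, and infinite families of them are obtained by doubling \cite{allcock}. They show that $S^5$ is a quotient of $H^5$. We know of no earlier result which realises all manifolds in some dimension greater than four; the survey \cite{PP2} discusses what is expected.

Besides the shortage of polytopes, there is a topological difficulty. Hyperbolic manifolds have no rational Pontrjagin classes, so the class $p_1(M)$ must be accounted for by the singular set of the orbifold.

\subsection{A flat picture of the construction}

The argument has a hyperbolic half and a flat half.

In \S\ref{polytopes} we give the 5-cube the structure of a hyperbolic orbifold with corners. Its facets meet at right angles, and each facet contains further right-angled corners, in a pattern which we may prescribe. When such cubes are glued together by reflections, the additional corners become a singular set of cone angle $\pi$. In this way any given hypersurface in a coordinate hyperplane can be placed in the singular set of a hyperbolic orbifold, and a double cover branched along it is again a hyperbolic orbifold.

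In \S\ref{flexibility} and \S\ref{structures} we show that every 5-manifold has a flat structure with branching of just this kind, apart from some solid tori which carry $p_1$. Gromov's $h$-principle provides the structure outside a ball. To fill in the ball we must push an immersed hypersurface \emph{backwards} while only ever adding material in front of it. This is achieved by going the long way round $S^5$, at the price of branching along 3-spheres. The main point is that these spheres can all be put in coordinate hyperplanes. The two halves are joined in \S\ref{hyperbolisation}.

Several ideas are borrowed. The use of self-covers of a flat orbifold to spread out the singular set of a hyperbolic one goes back to \cite{HLMW}, and replacing cubes by hyperbolic pieces is the method of Charney and Davis \cite{CD}; unlike theirs, our pieces are balls. The local move of \S\ref{lens section} is a branched counterpart of the wrinkles of Eliashberg and Mishachev \cite{EM}. The study of branch loci through Thom spaces, used in \S\ref{branch locus}, follows Brand \cite{brand}.

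\subsection{Conventions}

We pass between smooth and PL objects by Whitehead triangulation, and use regular neighbourhood theory \cite{RS} freely, including its stratified and equivariant forms.

A decomposition of a manifold into \emph{regions} is \emph{simple} if it is locally modelled on the decomposition dual to a triangulation. Its \emph{interface} is the set of points lying in more than one region. A polytope \emph{refines} a decomposition of the sphere if, under some PL homeomorphism, each region is a union of facets. The \emph{handle} $h(\sigma)$ of a simplex $\sigma$ in a triangulation is the star of its barycentre in a second derived subdivision. The handles form a simple decomposition.

A ball with a finite group action is \emph{linear} if the action is conjugate to an orthogonal one. Such a ball is equivariantly a cone on its boundary. Every compact contractible PL manifold of dimension at most three with a finite group action is a linear ball, by the Poincar\'e conjecture and \cite{DL,lange}.

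\section{Coxeter polytopes with finely divided boundary}\label{polytopes}

\subsection{The prism}

Let $\phi=(1+\sqrt5)/2$. Consider the form $-\phi x_0^2+x_1^2+\dots+x_n^2$ on the $\Z[\phi]$-lattice with basis $v_0,\dots,v_n$, and put
\[
e_0=\phi^{-1}v_0+\phi v_1,\qquad e_i=v_{i+1}-v_i\quad(0<i<n),\qquad e_n=-v_n .
\]
We use the following result of Bugaenko \cite{bugaenko} on the group generated by all the reflections which preserve this lattice. For $n=4$ its simple roots are $e_0,\dots,e_4$, and it is the symmetry group of the tiling of $H^4$ by right-angled 120-cells. The walls of that tiling are the hyperplanes orthogonal to vectors of norm 1. For $n=5$ the simple roots are $e_0,\dots,e_5$ and $t=\phi v_0+v_1+\dots+v_5$, and the group is $W$. Its fundamental polytope $\Delta$ is a compact prism with base in $\Theta=t^\perp$.

From now on $n=5$. We call a hyperplane \emph{short} if it is orthogonal to a lattice vector of norm 1. Among the walls of $\Delta$, only $e_5^\perp$ is short. Hence the images of $\Delta$ under the reflections in $e_0,\dots,e_4,t$ fill out a chamber $\mathcal P$ of the arrangement of short hyperplanes. This is a right-angled polyhedron with infinitely many facets, all compact. It contains $\Theta$ and lies within bounded distance of it.

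The hyperplanes $x_1=0,\dots,x_4=0$ give four facets of $\mathcal P$ which meet along an edge. We call them \emph{special}. They are permuted by the half-turn $\tau\in W$ which exchanges $x_1$ with $x_2$ and $x_3$ with $x_4$. Let $G=\Z_2^4\rtimes\langle\tau\rangle$ be the group generated by $\tau$ and the reflections in the special facets.

An \emph{even polytope} is a compact convex union of $W$-images of $\Delta$ whose dihedral angles are all $\pi/2$ or $\pi/4$. A facet is \emph{right} if all its dihedral angles are $\pi/2$. It has \emph{depth at least $d$} if every facet within distance $d$ of it, in the adjacency graph, is right.

\begin{lemma}\label{seed}
For every $d$ there is a $\tau$-invariant even polytope which agrees with $\mathcal P$ near all facets within distance $d$ of the special ones.
\end{lemma}

\begin{proof}
The vectors $e_0,\dots,e_3$ generate a root system of type $H_4$. Extend $e_1,e_3$ to four mutually orthogonal roots $f_1,\dots,f_4$ of this system; they have norm 2. The vector
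\[
v=\phi^4v_0+\phi^3(v_1+\dots+v_4)+v_5
\]
is orthogonal to $e_0,\dots,e_3,t$ and has norm $-2\phi$. So $v,f_1,\dots,f_4$ span a sublattice of $t^\perp$ which is the lattice for $n=4$ with its form multiplied by 2. Consequently $\Theta$ has a tiling by right-angled 120-cells whose walls are orthogonal to lattice vectors of norm 2. It is $\tau$-invariant, since $\tau$ is the product of the reflections in $e_1$ and $e_3$.

The reflections in these vectors belong to $W$. They preserve $\Theta$ and the short hyperplanes, and so they preserve $\mathcal P$. Their mirrors therefore meet the facets of $\mathcal P$ at angles $\pi/2$ or $\pi/4$. Now take a large $\tau$-invariant compact convex union of 120-cells in $\Theta$, and the part of $\mathcal P$ which projects orthogonally to it.
\end{proof}

\subsection{Enlarging a polytope}

Let $P$ be an even polytope. Its nerve $L$ is a triangulation of $S^4$ with one vertex for each facet; we write $F_\sigma$ for the face dual to a simplex $\sigma$. A set of facets has a common point exactly when the corresponding reflections generate a finite group \cite{vinberg}. So if a right facet is adjacent to all the vertices of a simplex, it spans a simplex with them. Moreover, four right facets never form a 4-cycle without a diagonal, because $W$ contains no $\Z^2$.

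For a simplex $\rho$ and a vertex $v$, let $t_\rho(v)$ be the set of vertices of $\rho$ which are neither equal nor adjacent to $v$. We say $v$ is \emph{far} from $\rho$ if $t_\rho(v)=\rho$.

\begin{lemma}\label{far}
Suppose the vertices of $\rho$ have depth at least $1$.
\begin{enumerate}
\item If $v$ and $w$ are adjacent, then one of $t_\rho(v),t_\rho(w)$ contains the other.
\item The union of the facets far from $\rho$ is a ball, linear for the symmetries of $P$ which preserve $\rho$. The same holds in the link of any simplex, provided this link contains $\rho$. In particular the far vertices of such a link span a contractible complex.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a\in t_\rho(v)\setminus t_\rho(w)$ and $b\in t_\rho(w)\setminus t_\rho(v)$, then $v,w,a,b$ is a 4-cycle of right facets without a diagonal. This proves the first part.

Let $N$ be the subcomplex spanned by the vertices which are not far. If $\beta\subset N$ is a simplex disjoint from $\rho$, then by the first part the vertices of $\rho$ adjacent to all of $\beta$ form a non-empty simplex $n(\beta)$. Collapsing the simplices $\beta*n(\beta)$ in order of decreasing dimension of $\beta$ collapses $N$ to $\rho$. So the facets which are not far form an equivariant regular neighbourhood of a fixed point. The action on $\partial P$ is linear, by radial projection, and hence the complement is a linear ball. The argument in a link is identical.
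\end{proof}

Let $S$ be a set of facets of depth at least 1, invariant under a group of symmetries of $P$. Write $L_S$ for the subcomplex spanned by $S$. For $\sigma\in L_S$ let $w_\sigma$ be the product of the commuting reflections in the vertices of $\sigma$, and put
\[
P^+=P\cup\bigcup_{\sigma\in L_S}w_\sigma P .
\]
Let $K$ be obtained from $L$ by starring the simplices of $L_S$ in order of decreasing dimension. The decomposition dual to $K$ has a handle $h(\sigma)$ around each face $F_\sigma$, $\sigma\in L_S$, and one region for each facet outside $S$.

\begin{lemma}\label{enlarge}
$P^+$ is an even polytope, and it equivariantly refines the decomposition dual to $K$.
\end{lemma}

\begin{proof}
In the tiling generated by $P$, the chambers of $P^+$ are those separated from $P$ by no walls other than the hyperplanes $H_a$ of the facets $a\in S$. So $P^+$ is convex. Its facets lie in the hyperplanes $w_\sigma H_v$, and are indexed by the pairs $(\sigma,v)$ where either $\sigma\in L_S$ and $v$ is far from $\sigma$, or $\sigma=\emptyset$ and $v\notin S$. Each dihedral angle is an angle of $P$. The facets with a common point are the subsets of the form $\{(t_\rho(v),v):v\in\beta\}$, for $\rho\in L_S\cup\{\emptyset\}$ and $\beta\in L$.

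Send $(\sigma,v)$ to the vertex $\sigma$ of $K$ if $\sigma\neq\emptyset$, and to $v$ otherwise. By Lemma \ref{far}(1), this is a simplicial map from the nerve of $P^+$ to $K$.

\emph{Its fibres are contractible.} A simplex of $K$ consists of a chain $\sigma_0\subset\dots\subset\sigma_k=\rho$ in $L_S$ and a simplex $\upsilon$ with no vertices in $S$. If the chain is empty, the fibre is a point. Otherwise we work in the link of $\upsilon$. The fibre over an interior point is the complex of cells $\beta_0\times\dots\times\beta_k$, where the $\beta_i$ are non-empty simplices which together span a simplex, and $t_\rho=\sigma_i$ on the vertices of $\beta_i$. For $k=0$ it is contractible by Lemma \ref{far}(2).

For $k>0$ put $\mu=\rho\setminus\sigma_{k-1}$. Forgetting $\beta_k$ maps the fibre to the one defined by $\sigma_0\subset\dots\subset\sigma_{k-1}$ in the link of $\mu$, which is contractible by induction. The preimage of a point is spanned by the vertices $w$ in the link of $\beta_0*\dots*\beta_{k-1}$ which are far from $\rho$. For $w$ in this link, $t_\rho(w)$ is comparable with $\sigma_{k-1}$, so $w$ is far from $\rho$ if and only if it is far from $\mu$. The preimages are thus contractible by Lemma \ref{far}(2), and so is the fibre.

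Let $B_\sigma$ be the union of the facets $(\sigma,v)$. The regions $B_\sigma$ and the facets $(\emptyset,v)$ form a simple decomposition with nerve $K$. Each intersection of regions is a regular neighbourhood of a fibre, so those of dimension at most three are linear balls. The facets $(\emptyset,v)$ are convex. If we show that each $B_\sigma$ is a linear ball, then coning over the cells in turn gives the required homeomorphism.

We argue by downward induction on $\sigma$. Put $V=\bigcup_{\sigma'\supsetneq\sigma}B_{\sigma'}$. Then $B_\sigma\cup V$ is the union of the facets lying entirely beyond all the walls $H_a$, $a\in\sigma$. These are the facets far from $\sigma$ in the even polytope which these walls cut off from $P^+$. So $B_\sigma\cup V$ is a linear ball. By induction, $(V,V\cap B_\sigma)$ is equivariantly homeomorphic to the corresponding pair formed by the handles. In that pair, $\bigcup_{\sigma'\supsetneq\sigma}h(\sigma')$ is a collar on its intersection with $h(\sigma)$, being a regular neighbourhood, outside $h(\sigma)$, of a subcomplex of the link of the vertex $\sigma$. Thus $B_\sigma\cup V$ is $B_\sigma$ with a collar attached to part of its boundary, and the two are equivariantly homeomorphic.
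\end{proof}

The group $G$ acts linearly on the unit sphere $S^4$ at the midpoint of the special edge.

\begin{proposition}\label{fine}
Given finitely many subpolyhedra of $S^4$, there are a $G$-invariant triangulation in which they are subcomplexes and a $G$-invariant even polytope $\tilde P$ which equivariantly refines its handle decomposition. The facets of $\tilde P$ which meet the interface are right, and those which meet a special hyperplane are short.
\end{proposition}

\begin{proof}
Take $P$ from Lemma \ref{seed}, let $\rho$ be the simplex of special facets, and let $\tilde P_0$ be the union of the sixteen copies of $P$ around the special edge. Divide $\partial\tilde P_0$ into the individual facets which meet a special hyperplane and the sixteen copies of the part of $\partial P$ far from $\rho$. This far part meets a face $F_\beta$, where no vertex of $\beta$ is far from $\rho$ or in $\rho$, in the part of $\partial F_\beta$ far from $n(\beta)$. By Lemma \ref{far}, all the regions and their intersections are linear balls. So the decomposition is dual to a $G$-triangulation $K_0$ of $S^4$. This triangulation does not depend on $d$ once $d$ is large, while the depth of the facets meeting the interface tends to infinity with $d$.

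Now suppose that an even polytope equivariantly refines the decomposition dual to a triangulation $K_m$. Let $S$ be the set of facets meeting the interface, and suppose they have depth at least $d'+2$. Apply Lemma \ref{enlarge}. Assign each handle $h(\sigma)$ to the smallest face of the decomposition which contains $F_\sigma$, and the other facets to their own regions. For $j\leq3$ the handles assigned to faces of dimension at most $j$ form a derived neighbourhood of the $j$-skeleton. By uniqueness of derived neighbourhoods, $P^+$ refines the handle decomposition of $K_m$, which is dual to a derived subdivision $K_{m+1}$.

If $(\sigma,v)$ meets the new interface, then $v$ is within distance 2 of $S$. The folding map $P^+\to P$ takes $(\sigma,v)$ to $v$ and preserves adjacency and angles, so $(\sigma,v)$ has depth at least $d'$. The folding map is also equivariant, so the facets meeting a special hyperplane remain short.

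Hence we may iterate as often as we wish, provided $d$ was chosen large enough. Any finite collection of subpolyhedra consists of subcomplexes of some iterated derived subdivision \cite[Ch.~1]{zeeman}. Applying this in $S^4/G$ finishes the proof.
\end{proof}

\subsection{Two hyperbolic cubes}\label{cubes}

Let $C=[0,1]^5$ and $C_0=C\cap\{x_4=0\}$. Put
\[
D=C\cap\{x_1=x_2=\tfrac12\},\qquad \lambda=D\cap C_0 .
\]
Let $J\subset C_0$ be the union of the \emph{wall} $\{x_3=\frac12\}$ and the two \emph{bands}
\[
\{x_2=\tfrac12,\ x_1\geq\tfrac12,\ x_3\leq\tfrac12\},\qquad\{x_2=\tfrac12,\ x_1\leq\tfrac12,\ x_3\geq\tfrac12\}.
\]
The bands are attached to the square $\lambda$ from opposite sides, and they cut the wall in two. A band can be continued to the other one through either half of the wall, making half a turn about $\lambda$ in one direction or the other.

Take any triangulation of $\partial C$ in which the faces of $C$, the sphere $\partial D$, the wall and the bands are subcomplexes. In each facet of $C$ form the handle decomposition, choosing the new vertices independently for different facets and in general position. The result is a simple decomposition $\mathcal H$ of $\partial C$. Let $T\subset C_0$ be the union of the handles of the simplices of $\lambda$.

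By a \emph{tiling} of a 5-manifold we mean a PL map to $\Delta$ which exhibits it as a finite union of copies of $\Delta$, glued by the identity along pairs of facets. Each codimension-two face of a tiling has a total hyperbolic angle.

\begin{proposition}\label{tiles}
There are tilings $p,p_0\colon C\to\Delta$ with the following properties.
\begin{enumerate}
\item In the interior of $C$ all angles are $2\pi$ or $\pi$, and $D$ is a union of faces of angle $\pi$. On $\partial C$ all angles are $\pi$, $\pi/2$ or $\pi/4$.
\item For $p$, the interface of $\mathcal H$ is a union of faces of angle $\pi/2$.
\item For $p_0$, the same is true of $\partial T$, of $J\cap T$, and of the interface of $\mathcal H$ outside $T$.
\item $p=p_0$ on the facets of $C$ which are disjoint from $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a polytope $\tilde P$ as in Proposition \ref{fine}, put $Q=\tilde P/G$. It is the quotient by $\tau$ of the part of $\tilde P$ in one orthant. It is also the cone on $B=\partial\tilde P/G\cong S^4/G$. With the image of the fixed set of $\tau$, each of $Q$ and $B$ is an unknotted ball pair. The angle in the interior of $Q$ is $\pi$ along this image and $2\pi$ elsewhere.

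We have $\partial Q=B\cup U$, where $U$ is the image of the special facets. It is the cone on $\partial B$, modelled on $(\partial[0,\infty)^4/\tau)\times\R$. The first factor is a 3-space, divided by a plane into the images of $\{x_1=0\}$ and $\{x_3=0\}$. The plane contains two rays, the images of the coordinate axes. In each half-space a sector, the image of $\{x_1=x_2=0\}$ or $\{x_3=x_4=0\}$, joins the fixed line of $\tau$ to one of these rays, a different ray in each case. This is exactly the way the wall and the bands sit around $\lambda$. So $U$, with its fixed set and the faces between special facets, is homeomorphic to $(T,\lambda,J\cap T)$.

Add a thin collar to $T$ in $\partial C$, along which $\mathcal H$ and $\partial D$ are products, and call the result $T_1$. Both $T_1$ and the closure of its complement meet $\partial D$ in unknotted discs. We can therefore identify each with $B$, extending the identification $\partial T_1\cong\partial T\cong\partial B$ and matching $\partial D$ with the fixed set. This makes $\partial C$ the double of $B$. Now choose $\tilde P$ and its triangulation so that every region of $\mathcal H$ is a subcomplex of the doubled triangulation.

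Order the regions of $\mathcal H$, and give each handle of the doubled triangulation to the first region containing its simplex. This replaces the first region by its derived neighbourhood, then does the same to the second in what is left, and so on. Each step adds a collar, since $\mathcal H$ is simple and is transverse to $\partial D$ and to the strata of $\partial B$. So after an isotopy which preserves these strata and $\partial D$, every region of $\mathcal H$ is a union of handles.

Let $Q'$ be two copies of $Q$ glued along $U$. The facets adjacent to $U$ are orthogonal to it, so $Q'$ has no corner along $\partial U$. We have identified $\partial C$ with $\partial Q'$ so that each region of $\mathcal H$ is a union of facets. Extend this to a homeomorphism of unknotted ball pairs, taking $D$ to the doubled fixed set. This defines $p$.

For $p_0$, use the same identification of the complement of $T_1$ with $B$, shrink the collar, and identify $T$ with $U$. Then extend to a homeomorphism $C\to Q$ taking $D$ to the fixed set. Nothing has changed on the facets disjoint from $\lambda$. The assertions about angles follow from those in Proposition \ref{fine}.
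\end{proof}

\section{Branched covers with level branch loci}\label{flexibility}

\subsection{Flat models}

Let $\Lambda$ be the group generated by the reflections of $\R^5$ in the hyperplanes $x_i\in\Z$, so that $\R^5/\Lambda=C$. A map from a 5-manifold to $C$ is \emph{flat} if it is locally of the form $\R^5/\Lambda'\to C$, for a finite orientation-preserving subgroup $\Lambda'\subset\Lambda$. For example, the double of a box with integer vertices has a flat map to $C$. A \emph{sheet} is a hypersurface given in such charts by $x_i=c$, where $\Lambda'$ preserves $x_i$ and $c$ is rational with odd denominator. These values are dense, so we may choose $c$ freely whenever it is subject only to open conditions.

Fix a positive integer $L_0$. Let $\Pi$ be the double of the half-strip $[-L_0,\infty)\times[0,1]$ in the coordinates $(x_1,x_5)$. It is a plane with two cone points of angle $\pi$, and it contains the cylinder $\{x_1>-L_0\}\times\R/2\Z$. Put
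\[
X=\Pi\times\R^3,
\]
with coordinates $x_2,x_3,x_4$ on the second factor. It has a flat map to $C$. Extend the flat smooth structure over the cone points and identify $\Pi$ with $\R^2$. Then $X\cong\R^5$, and its singular set $\Sigma$ is a pair of parallel 3-planes. We write $S^5=X\cup\infty$. A \emph{level sphere} is a smoothly embedded 3-sphere in $X$ which lies in a sheet.

Let $Y$ be a closed oriented 4-manifold. For immersions $\iota_0,\iota_1\colon Y\to S^5$, we write $\iota_0\prec\iota_1$ if they are the two ends of a map $Y\times[0,1]\to S^5$ of the following kind. The map is an orientation-preserving local diffeomorphism, except along finitely many disjoint 3-spheres in the interior. Near each of these it is a double cover branched over a level sphere.

The relation $\prec$ is transitive. It is also open in both arguments, since such a map can be perturbed near the boundary. The goal of this section is the following.

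\begin{proposition}\label{flexible}
If $\iota_0,\iota_1\colon Y\to X$ are transverse to $\Sigma$ and regularly homotopic in $S^5$, then $\iota_0\prec\iota_1$.
\end{proposition}

Given an orientation-preserving immersion $j\colon Y\times\R\to S^5$ and functions $u,w$ on $Y$, we write $u\prec w$ if the restrictions of $j$ to their graphs are so related. Clearly $u<w$ implies $u\prec w$. We need to allow $u>w$ in places.

\subsection{Turning a lens inside out}\label{lens section}

\begin{lemma}\label{lens}
Let $A_1,\dots,A_m\subset Y$ be disjoint closed discs, with $u<w$ outside their interiors. Suppose $j$ embeds each $A_i\times I$, where $I$ is an interval containing the values of $u$ and $w$. Suppose also that on each $\partial A_i$ there is a function $h$, with $u<h<w$, whose graph is mapped to a level sphere. Then $u\prec w$.
\end{lemma}

\begin{proof}
It suffices to describe the construction over one disc $A$. Extend $h$ to functions $h^+>u$ and $h^-<w$ on $A$, with $h^-<h^+$ in the interior and with graphs meeting at a positive angle $\theta$. Take the pieces $\{u\leq t\leq h^+\}$ and $\{h^-\leq t\leq w\}$ over $A$ and the piece $\{u\leq t\leq w\}$ over the complement of $A$. Glue them along their common faces over $\partial A$. The result is $Y\times[0,1]$ with a lens-shaped ball removed.

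The lens $\{h^-\leq t\leq h^+\}$ is a standard ball in $S^5$. Fill the hole with the closure of its \emph{complement}. We recover $Y\times[0,1]$, together with a map to $S^5$ which is a local homeomorphism across both faces of the lens. Around the graph of $h$ the total angle is $(2\pi+\theta)+(2\pi-\theta)=4\pi$. So there the map is a double cover branched over a level sphere.
\end{proof}

\subsection{Moving a graph backwards}

We consider two kinds of chart $A\times B\times I\to X$, with coordinates $(z,y,t)$, where $B\subset\R^k$ is a cube. In a \emph{regular} chart, $k=4$, $A$ is a point and $(y,t)$ are flat coordinates away from $\Sigma$. In a \emph{singular} chart, $k=2$, $A$ is a disc about a cone point of $\Pi$ and $(y,t)$ are $x_2,x_3,x_4$, up to order and sign. In both cases the coordinate hypersurfaces of $y_i$ and $t$ are sheets.

\begin{lemma}\label{graphs}
Suppose that $j$ restricts to such a chart over $A\times B\subset Y$. If $u,w$ take values in the interior of $I$, and $u<w$ outside a compact subset of the interior of $A\times B$, then $u\prec w$.
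\end{lemma}

\begin{proof}
Choose a small $\epsilon>0$ such that $u+10\epsilon<w$ outside a compact set $K$ in the interior of $A\times B$. We first assume that $u$ varies by less than $\epsilon/4$ on each $A\times\{y\}$, which is automatic for a regular chart.

The idea is to dig many small pits with horizontal rims, and then cut down the thin walls between them, one family at a time, along the hypersurfaces $y_i=c$. To do this we tilt the vertical direction. For small $\delta>0$, use coordinates in which the old $y_i$ becomes $y_i+\delta t$ over a smaller product $A_1\times B_1$ containing $K$ in its interior, and is unchanged near the boundary of $A\times B$. Over $A_1\times B_1$ the sheets are now the graphs
\[
t=c\qquad\text{and}\qquad t=(c-y_i)/\delta .
\]
The functions $u$ and $w$ change by $O(\delta)$ in $C^1$.

Put $b=w-2k\epsilon$. Choose $a\geq b$ with $a>u+\epsilon$ everywhere and $a=b$ outside a small neighbourhood of $K$. We can do this with $C^1$ bounds independent of $\delta$. Let $0<\theta\ll\eta$, and let $\chi\colon\R\to[0,1]$ equal $1$ near $\eta\Z$ and have its support at distance less than $\theta$ from $\eta\Z$. Starting from $w_k=b$, define for $i=k,\dots,1$
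\[
\zeta_i=y_i+\delta w_i,\qquad w_{i-1}=w_i+\chi(\zeta_i)(a-w_i).
\]
Then $w_i=b+\xi_i(a-b)$, where $\xi_i\in[0,1]$ is a function of $\zeta_{i+1},\dots,\zeta_k$ alone. For given $z$ and $\zeta$, the equations
\[
y_i=\zeta_i-\delta\bigl(b+\xi_i(\zeta)(a-b)\bigr)(z,y)
\]
define a contraction in $y$ when $\delta$ is small, uniformly in $\eta$ and $\theta$. So $(z,\zeta)$ are coordinates on $A_1\times B_1$, and $|\zeta-y|=O(\delta)$. Fix a $\zeta$-box with faces on the grid $\eta\Z^k$, whose product with $A_1$ contains the support of $a-b$ in its interior. In what follows, we round the corners of all discs.

The grid divides this product into cells. Near the boundary of each cell, and outside all of them, we have $w_0=a>u+\epsilon$. If $\eta$ and $\delta$ are small, $u$ varies by less than $\epsilon/2$ on each cell, so there is a constant lying between $u$ and $w_0$ near its boundary. Lemma \ref{lens}, applied to slightly smaller cells, gives $u\prec w_0$.

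Next, $w_{i-1}=w_i$ outside the interiors of the disjoint slabs $\{|\zeta_i-c|\leq\theta\}$ of the box, where $c\in\eta\Z$. On such a slab,
\[
|w_i-(c-y_i)/\delta|\leq\theta/\delta,
\]
which is less than $\epsilon$ if we choose $\theta$ last. Lemma \ref{lens} gives $w_{i-1}-\epsilon\prec w_i+\epsilon$, and the same holds after adding a constant to both sides. Hence
\[
u\prec w_0\prec w_1+2\epsilon\prec\dots\prec w_k+2k\epsilon=w .
\]

It remains to treat a singular chart in general. Over a sufficiently small disc about the cone point, $u$ varies as little as we like in the $z$-direction. So the case just proved gives $u\prec u_1$ for a function $u_1<u+\epsilon$ such that $u_1<w-\epsilon$ near $\Sigma$. The compact set $\{u_1\geq w-\epsilon\}$ is covered by the interiors of finitely many cubes, each inside the base of a regular chart. Apply the regular case to each in turn, lowering the function below $w-\epsilon$ on that cube. We can arrange that these steps together raise it by less than $\epsilon$ anywhere. We finish below $w$.
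\end{proof}

\subsection{Regular homotopies}

Call an immersion $\iota\colon Y\to S^5$ \emph{good} if it avoids $\infty$ and is transverse to $\Sigma$, except possibly at interior points of one embedded disc $A$. We require of this disc that $\iota(\partial A)$ is a limit of level spheres which are graphs of positive functions over $\partial A$.

\begin{lemma}\label{loop}
If $\iota$ is good then $\iota\prec\iota$.
\end{lemma}

\begin{proof}
Extend $\iota$ to an immersion of $Y\times\R$. Each point of $Y$ outside the interior of $A$ has a neighbourhood which is a graph in a regular or singular chart. Take a partition of unity $\rho_1,\dots,\rho_m$, with $\rho_1$ supported inside $A$ and each of the others inside such a neighbourhood. Put
\[
u_i=\kappa\,(i\epsilon-\rho_1-\dots-\rho_i),\qquad m\epsilon<1,
\]
with $\kappa>0$ small. Lemma \ref{lens} gives $0\prec u_1$. For $i>1$ the graphs of $u_{i-1}$ and $u_i$ are $C^1$-close to $\iota$, so they are graphs in the $i$th chart, and Lemma \ref{graphs} gives $u_{i-1}\prec u_i$. Finally $u_m<0$, so $u_m\prec0$.
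\end{proof}

\begin{proof}[Proof of Proposition \ref{flexible}]
By Lemma \ref{loop} and openness, any two immersions sufficiently close to a good one are related in both directions. So the ends of a path of good immersions are related.

Suppose first that the regular homotopy stays in $X$. Generically it is transverse to $\Sigma$, apart from finitely many times at which there is a single tangency of Morse type. Near such a tangency take a small round ball, and let $A$ be the disc it cuts from the tangent branch. Some point of $\Sigma$ on the boundary of the ball does not lie on $\iota(\partial A)$. An isotopy of $X$ preserving $\Sigma$ flattens the boundary of the ball, minus a small neighbourhood of this point, into a sheet $x_4=c$. Afterwards the immersion is good, since $\iota(\partial A)$ can be pushed forwards within the sheet. We perform this isotopy just before the tangency and undo it just after. This gives a path of good immersions.

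In general, the homotopy passes through $\infty$ at finitely many times. Using an isotopy of $S^5$ which fixes $\infty$, we arrange that at each such time the branch through $\infty$ agrees near that point with $\{x_4=0\}\cup\infty$. After a perturbation elsewhere the immersion is good, so nearby immersions just before and after are related. The rest of the homotopy lies in $X$.
\end{proof}

\section{Branched flat structures on five-manifolds}\label{structures}

\subsection{A creased solid torus}\label{crease}

A hypersurface in a sheet has a nowhere-vanishing normal vector field, so branching along such hypersurfaces cannot produce $p_1$. We need one further model.

In $S^4=\R^4\cup\infty$ let $\Omega$ be the closed disc $\{x_1=x_2=\frac12,\ x_4\geq0\}\cup\infty$. Its boundary $\ell$ is a circle in the 3-sphere $\{x_4=0\}\cup\infty$. Attach to $\ell$ a thin annulus in this 3-sphere which winds once around $\ell$. The union is a disc $F$, creased along $\ell$. It contains $\infty$ in its interior and can be smoothed by a small isotopy.

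Along $\partial F$ the field $\partial/\partial x_4$ is normal to $F$. Its relative Euler number is $\pm1$. Indeed, it can be deformed across the crease into the direction of the annulus, and this direction turns once in the $(x_1,x_2)$-plane, which is the normal plane of $\Omega$.

Let $N_F$ be a tubular neighbourhood of $F$. Its boundary lies in a bounded subset of $\R^4$. We fix the integer $L_0$ of \S\ref{flexibility} so that $|x|<L_0$ there. For a large integer $L$, identify $S^4$ with the double of the box $[-L,L+1]^2\times[-L,L]^2$, by inversion in its centre. This preserves $\Omega$ and $\{x_4=0\}$. For $k=1$ or $2$ we obtain a flat map
\begin{equation}\label{model}
N_F\times\R/2k\Z\longrightarrow C .
\end{equation}
Near the boundary it factors through an immersion into the cylindrical part of $X$.

\begin{definition*}
A \emph{branched flat structure} on a closed 5-manifold $M$ consists of a closed submanifold $R$ of codimension two, a double cover $q\colon N\to N'$ branched along $R$, where $N$ is a tubular neighbourhood and $N'$ a disc bundle over $R$, and a map $f\colon M\to C$. We require that $f$ is flat outside $R$, and that $f|_N=f'\circ q$ for a flat map $f'$. We also require that $R\subset N'$ is the union of finitely many solid tori $\Omega\times S^1$, near which $(N',R,f')$ is given by \eqref{model}, and a compact hypersurface $Z$ in a sheet.
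\end{definition*}

\subsection{Choosing the branch locus}\label{branch locus}

For a real plane bundle $\nu$, let $\nu'=\nu/\pm1$. This is again a plane bundle, and squaring in the fibres gives a branched double cover $q\colon\nu\to\nu'$. Suppose $R\subset M$ has normal bundle $\nu$. Let $T_RM$ be the bundle obtained by gluing $TM$ outside $R$ to $q^*T\nu'$ near $R$, using $dq$. Write $\alpha=\det TM$.

\begin{lemma}\label{formal}
In every closed 5-manifold there is a closed submanifold $R$ of codimension two such that $T_RM$ is stably isomorphic to $\alpha\oplus\R^4$.
\end{lemma}

\begin{proof}
On the total space of the universal plane bundle, $dq$ identifies the pull-backs of $\nu$ and $\nu'$ away from the zero section. Their difference is classified by a map $\vartheta\colon MO(2)\to BSO$ from the Thom space. The pull-back of $\vartheta$ under the Pontrjagin--Thom map of $R$ is $T_RM-TM$. So we must lift the stable class of $\alpha-TM$ through $\vartheta$.

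The groups $\pi_i(MO(2))$ for $i=2,3,4$ are $\Z_2,0,\Z$. The last is the cobordism group of surfaces in $S^4$, and is generated by a surface of normal Euler number 2 \cite{CKSS}. The map $\vartheta$ is an isomorphism on $\pi_2$, since on one fibre the clutching function has degree one. To compute on $\pi_4$, let $u$ be the twisted Thom class. Relative to the radial section, $\nu$ and $\nu'$ have Euler classes $u$ and $2u$, so $p_1(\vartheta)=3u^2$. Hence the generator is sent to a bundle with $p_1=\pm6$, which is three times a generator of $\pi_4(BSO)$.

Since $\pi_3(BSO)=\pi_5(BSO)=0$, the homotopy fibre of $\vartheta$ is 2-connected, with $\pi_3=\Z_3$ and $\pi_4=0$. There is thus a single obstruction. It comes from $H^4(BSO;\Z_3)$, and so it is a multiple of $p_1(M)$ modulo 3.

For oriented $M$, the Wu formula \cite{hirzebruch} gives $p_1\cup x=P^1x=0$ for all $x\in H^1(M;\Z_3)$. So $p_1=0$ modulo 3 by duality. The same holds for non-orientable $M$, since pull-back to the orientation cover is injective modulo 3.
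\end{proof}

\subsection{Existence}

We use Gromov's $h$-principle for immersions of open manifolds, in its relative form \cite{EMbook}. To cover the non-orientable case, we apply it to \emph{twisted immersions} into $X$. These are immersions of the orientation cover which intertwine the deck transformation with $x_2\mapsto-x_2$. Their derivatives are isomorphisms from the tangent bundle to $\alpha\oplus\R^4$. As $x_2\mapsto-x_2$ belongs to $\Lambda$, a twisted immersion determines a flat map to $C$.

\begin{theorem}\label{flat}
Every closed connected smooth 5-manifold has a branched flat structure.
\end{theorem}

\begin{proof}
Take $R$ and a stable isomorphism $\Phi\colon T_RM\to\alpha\oplus\R^4$ from Lemma \ref{formal}. Let $N'$ be the disc bundle of $\nu'$. We build the structure in four stages.

\emph{The solid tori.} Square a generic section of $\nu$. This gives a section of $\nu'$ with double zeros along a link. Near each component, perturb it from $z^2$ to $z^2-\epsilon$. If the component reverses the orientation of $R$, so that the monodromy is $z\mapsto\bar z$, take $\epsilon<0$; the new zero set is then one circle running twice along the old one. We obtain a section $s$ of $\nu'$ with transverse zeros along a link whose components have trivial normal bundles in $R$. Both $\nu'$ and $\alpha$ are trivial on these components.

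Near each component we may therefore identify $N'$ with $N_F\times\R/2k\Z$, and $R$ with $F\times\R/2k\Z$, so that $s$ corresponds to $\partial/\partial x_4$ along the boundary torus. We use the map \eqref{model} there.

The stable framing induced near the boundary by $X\cong\R^5$ extends over this piece. Indeed, it is the product of a stable framing of $S^4$ with a framing of the circle, twisted by $k$ full turns of the plane $\Pi$. Reversing the circle changes its orientation, and changing $k$ from 1 to 2 alters it by the generator of $\pi_1(\SO)$. The piece has the homotopy type of a circle. So with the right choices we may assume that $\Phi$ equals this framing.

\emph{The rest of $R$.} The remaining part of $R$ is a 3-manifold on which $s$ has no zeros. Spheres of dimension at least four are 3-connected. So we can deform $\Phi$ there, relative to the boundary tori, into an unstable isomorphism which takes $s$ to $\partial/\partial x_4$ and takes $TR$ and the complementary line in $\nu'$ to the sheet $\{x_4=0\}$. The $h$-principle gives a twisted immersion of this part of $R$ as a hypersurface in the sheet, extending the given one. Thickening it, we obtain $f'$ on all of $N'$, in the homotopy class of $\Phi$.

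\emph{The complement of a ball.} Near $\partial N$, the map $f'\circ q$ comes from a twisted immersion into $X$, and $\Phi$ is a stable extension of its derivative. Let $M_0$ be the complement of $N$ and of an open ball. Relative to $\partial N$ it has the homotopy type of a 4-complex, so the derivative extends to an isomorphism $TM_0\to\alpha\oplus\R^4$. By the $h$-principle, the twisted immersion extends over $M_0$.

\emph{The ball.} We are left with an immersion $\iota_0\colon S^4\to X$, which we may take to be transverse to $\Sigma$. Let $\iota_1$ be the boundary of a small ball embedded in $X\setminus\Sigma$, oriented so that the ball lies in front of it. By the Smale--Hirsch theorem, regular homotopy classes of immersions $S^4\to S^5$ are classified by $\pi_4(\SO(6))=0$. Proposition \ref{flexible} now gives $\iota_0\prec\iota_1$. Together with the small ball, this extends our map over the ball in $M$, with values in $S^5$ and branching over level spheres.

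Finally, identify $S^5$ with the double of a box $[-L_0,L]\times[-L,L]^3\times[0,1]$. For large $L$, we can do so by a homeomorphism which is the identity on a ball in $X$ containing $\iota_0(S^4)$ and all the level spheres. This gives a map from the ball to $C$. Adding the new branch spheres to $R$ completes the structure.
\end{proof}

\section{From flat to hyperbolic}\label{hyperbolisation}

\subsection{Two lemmas}

The first lemma is a form of Poincar\'e's polyhedron theorem.

\begin{lemma}\label{poincare}
Suppose a closed connected PL 5-manifold $M$ has a tiling in which every angle is of the form $2\pi/m$, with $m$ an integer. Then $M\cong H^5/\Gamma$ for a subgroup $\Gamma\subset W$ of finite index.
\end{lemma}

\begin{proof}
Let each Coxeter generator send a tile to its neighbour across the corresponding facet. The condition on angles says that the Coxeter relations hold. So $W$ acts transitively on the finite set of tiles; let $\Gamma$ be a stabiliser. Then $M$ and $H^5/\Gamma$ are made by the same gluings of facets. There are no further identifications in $M$, because in a manifold any two tiles around a face are joined by a chain of adjacent tiles around that face.
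\end{proof}

The second moves a hypersurface into an interface.

\begin{lemma}\label{snap}
Let $H$ be a triangulated 4-manifold and $Z\subset H$ a compact subcomplex which is a 3-manifold. Let $T_Z$ be the union of the handles of the simplices of $\partial Z$. There is an isotopy of $H$, supported near the handles which meet $Z$ and fixed near $\partial Z$, which takes $Z$ to the union of $Z\cap T_Z$ and a subset of the interface lying outside the interior of $T_Z$.
\end{lemma}

\begin{proof}
Consider the handles $h(\sigma)$ with $\sigma\subset Z$ and $\sigma\not\subset\partial Z$. They form an interval bundle over the closure of $Z\setminus T_Z$, in which $h(\sigma)$ is the part over the cell $Z\cap h(\sigma)$. This cell cuts the handle in two. Choose one half of each handle, and push the hypersurface across these halves in turn.

At each step the half-handle meets the current hypersurface in its base and the vertical faces over part of the boundary of the base. This is a 3-ball, so the move is an ambient isotopy. At the end, the part outside $T_Z$ consists of ends of the interval bundle and vertical faces between handles. All of these lie in the interface.
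\end{proof}

\subsection{Proof of Theorem \ref{main}}

Give $M$ a branched flat structure by Theorem \ref{flat}. We will change $q$ by composing it with homeomorphisms of $N'$ supported in the interior. This does not change the manifold $M$.

\emph{Subdividing.} Divide $C$ into $r^5$ small cubes, with $r$ odd, and fold them onto one of them, which we rescale to be $C$. Composing with this map preserves flatness. For a suitable large $r$, the finitely many sheets in use are unions of facets of cubes, and the cubes near $R$ lie well inside $N'$. Because $r$ is odd, each solid torus $\Omega\times S^1$ is a union of copies of $D$, and its boundary $\ell\times S^1$ is a union of copies of $\lambda$.

\emph{Adjusting the crease.} In each cube along $\ell$, follow the first band, then one half of the wall, then the second band. Neighbouring cubes are mirror images, so these pieces fit together into the product of $S^1$ with an annulus attached to $\ell$. Each of the even number of cubes along $\ell$ contributes half a turn, in whichever direction we choose. We choose the directions so that the total winding is that of the annulus in $F$. After an isotopy of the sheet which fixes $\ell\times S^1$, the hypersurface $Z$ agrees with this model near its boundary. Here and below, isotopies of a sheet are extended to $N'$ using a collar; they preserve $\Omega\times S^1$.

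\emph{Choosing the cubes.} Make $Z$ piecewise linear. Choose a fine triangulation of $\partial C$ as in \S\ref{cubes} in which $f'(Z)$ is a subcomplex, and let $p,p_0$ be given by Proposition \ref{tiles}. Pull the triangulation and its handles back to the sheets containing $Z$, and apply Lemma \ref{snap}. Then $f'$ maps $Z$ into the interface of $\mathcal H$. The only exception is in the cubes along $\ell\times S^1$, where it maps $Z$ into the union of $J\cap T$, $\partial T$ and the interface outside $T$.

\emph{Tiling.} Tile the cubes of $N'$ which meet a torus $\ell\times S^1$ using $p_0$. Tile the rest of $N'$, and the complement of $N$ in $M$, using $p$. The two kinds of cube meet only along facets disjoint from $\lambda$, where the tilings agree.

We check the angles before passing to the branched cover. Inside a cube they are $2\pi$ or $\pi$. In the interior of a facet two cubes meet, so the angles are $2\pi$, $\pi$ or $\pi/2$. Along a codimension-two face of $C$ there are two or four cubes, each contributing $\pi/2$, so the angle is $\pi$ or $2\pi$.

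Moreover, $R\subset N'$ is a union of faces of angle exactly $\pi$. For the solid tori this is part 1 of Proposition \ref{tiles}. For $Z$ it follows from parts 2 and 3, since two cubes each contribute $\pi/2$. Pulling back by $q$ therefore gives a tiling of $M$, with angle $2\pi$ along $R$ and the same angles as before elsewhere. Lemma \ref{poincare} completes the proof. \qed

\section{Concluding remarks}

We end with two questions which our method leaves open.

\subsection{Dimension six}

The arguments of \S\ref{flexibility} can be adapted to any dimension, but those of \S\ref{polytopes} are special to dimension five. They rely on the compactness of the facets of $\mathcal P$, which are right-angled 4-polytopes; the facets of a right-angled polyhedron in $H^6$ are never compact. There is also a new topological feature. The class $p_1$ of a 6-manifold need not vanish modulo 3, as $\mathbb{CP}^3$ shows, so Lemma \ref{formal} fails and other kinds of branching are needed.

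\begin{question}
Is every closed smooth 6-manifold a quotient of $H^6$?
\end{question}

This case is of interest in symplectic geometry, because the twistor space of an oriented hyperbolic 6-orbifold is a symplectic Fano orbifold \cite{FP}.

\subsection{The size of the orbifold}

Our construction gives no useful control on the index of $\Gamma$ in $W$. It passes through a regular homotopy, and then through repeated enlargements of a polytope. Theorem \ref{main} does, however, make the least possible index a finite invariant of closed 5-manifolds, and only finitely many manifolds have any given value of it.

\begin{question}
Is this least index bounded by a constant multiple of the least number of simplices in a PL triangulation of $M$?
\end{question}

The reverse inequality holds, since a tiling by prisms can be subdivided into a triangulation.

\begin{thebibliography}{99}

\bibitem{allcock} D. Allcock, \emph{Infinitely many hyperbolic Coxeter groups through dimension 19}, Geom. Topol. 10 (2006).

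\bibitem{brand} N. Brand, \emph{Classifying spaces for branched coverings}, Indiana Univ. Math. J. 29 (1980).

\bibitem{bugaenko} V. O. Bugaenko, \emph{Groups of automorphisms of unimodular hyperbolic quadratic forms over the ring $\Z[(\sqrt5+1)/2]$}, Moscow Univ. Math. Bull. 39 (1984).

\bibitem{CKSS} J. S. Carter, S. Kamada, M. Saito and S. Satoh, \emph{Bordism of unoriented surfaces in 4-space}, Michigan Math. J. 50 (2002).

\bibitem{CD} R. Charney and M. Davis, \emph{Strict hyperbolization}, Topology 34 (1995).

\bibitem{DL} J. Dinkelbach and B. Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009).

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Wrinkling of smooth mappings and its applications I}, Invent. Math. 130 (1997).

\bibitem{EMbook} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, American Mathematical Society, 2002.

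\bibitem{FP} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010); arXiv:0905.3237.

\bibitem{FP2} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi--Yau six-manifolds}, arXiv:1108.5944.

\bibitem{gromov} M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going}, in The Poincar\'e Conjecture, Clay Math. Proc. 19.

\bibitem{HLMW} H. Hilden, M. T. Lozano, J. M. Montesinos and W. Whitten, \emph{On universal groups and three-manifolds}, Invent. Math. 87 (1987).

\bibitem{hirzebruch} F. Hirzebruch, \emph{On Steenrod's reduced powers, the index of inertia, and the Todd genus}, Proc. Nat. Acad. Sci. USA 39 (1953).

\bibitem{lange} C. Lange, \emph{Equivariant smoothing of piecewise linear manifolds}, Math. Proc. Cambridge Philos. Soc. 164 (2018).

\bibitem{LM} F. Lin and B. Martelli, \emph{Symplectic four-manifolds and hyperbolic $\pi$-orbifolds}, arXiv:2610.15698.

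\bibitem{makarov} V. S. Makarov, \emph{On Fedorov groups of four- and five-dimensional Lobachevsky spaces}, Studies in General Algebra 1, Kishinev, 1968.

\bibitem{PP} D. Panov and A. Petrunin, \emph{Telescopic actions}, arXiv:1104.4814.

\bibitem{PP2} D. Panov and A. Petrunin, \emph{The telescopic construction; a microsurvey}, arXiv:1402.4503.

\bibitem{PV} L. Potyagailo and E. Vinberg, \emph{On right-angled reflection groups in hyperbolic spaces}, Comment. Math. Helv. 80 (2005).

\bibitem{RS} C. Rourke and B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{stover} M. Stover, \emph{A hyperbolic 4-orbifold with underlying space $\mathbb P^2$}, arXiv:2506.11667.

\bibitem{vinberg} E. B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

\bibitem{zeeman} E. C. Zeeman, \emph{Seminar on combinatorial topology}, IHES, 1963.

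\end{thebibliography}

\end{document}
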